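\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\def\QED{\mbox{\rule[0pt]{1.5ex}{1.5ex}}}
\def\cb{{\mbox{\tiny\it CB}}}
\newcommand{\Hsl}{H_{\rm sl}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\begin{document}
\title{On the Approximability of the Capacity of Computation Broadcast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In two-user computation broadcast, a transmitter that sees an i.i.d.\ source serves two users, each of which knows one function of the source and wants another. The capacity is known for linear functions and is open in general. How accurately it can be computed is determined here up to the value of one constant. It is shown that a single-letter rate is at least $3/4$ of the capacity for every source, and at least $5/6$ of it for the matching problems of Sun and Jafar. It is then shown that there is an absolute constant $\gamma_0>1$ such that no algorithm, whatever its running time, approximates the capacity within the factor $\gamma_0$, even for matching problems. Thus every computable expression misses the capacity by a fixed percentage on some source. The proof reduces the halting problem, with a constant gap, to a fixed system of equations in three unknown permutations, and shows that every near-optimal code for a suitable source contains an approximate solution of that system. The same inapproximability follows for the parallel repetition exponent of unique games.
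\end{abstract}

\section{Introduction}
Nodes in a distributed computation accumulate data that is related to what they will later request. The computation broadcast (CB) problem of Sun and Jafar \cite{SJ} is a minimal model of this situation. A transmitter observes an i.i.d.\ source $(w_1,w_1',w_2,w_2')$. User $j$ holds $w_j'$ and wants $w_j$, and one broadcast must satisfy both users. The capacity $C_\cb$ is the largest number of demanded bits delivered per broadcast bit.

The capacity is found in \cite{SJ} when the four variables are linear functions of uniform symbols. The linear theory has since been extended to three users \cite{YJ3} and to generic symmetric instances with many users \cite{YJK}. Without linearity there are exact answers for special pairs of functions \cite{RD} and graph-theoretic bounds in general \cite{Malak}. The problem is a case of source coding for two decoders with non-degraded side-information \cite{HB,Kaspi}, which has been open since 1985. Sun and Jafar identified the \emph{matching} problems as the probable core of the difficulty. They asked for the capacity of these problems, and for a scheme that works well on every source.

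A capacity characterization should at least allow the capacity to be computed \cite{Korner}. When no exact one is in sight, the usual remedy is an approximate one, for example a formula whose relative error vanishes as the alphabets grow. We determine how far this remedy can go for two-user computation broadcast.

Our contributions are as follows. First, a single-letter converse shows that superposition and binning achieve at least $3/4$ of the capacity of every source, and at least $5/6$ of the capacity of every matching problem. Second, and this is the main result, no algorithm approximates the capacity of matching problems within a certain absolute factor $\gamma_0>1$. Hence the best ratio that computable formulas can approach is a constant in $(1,4/3]$. We do not determine this constant. Along the way we find that the capacity stated in \cite{SJ} for minimally structured matching problems is too small.

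Undecidability is known for exact questions about network coding and entropic matroids \cite{Li,KY}, where the network grows with the instance. Here the network is fixed and the gap is a fixed fraction of the answer. The recent proof that Marton's bound is not tight \cite{HLL} rules out one formula for a related problem, but does not concern computability. Our source of undecidability is the theorem of Bowen, Chapman and Vidick \cite{BCV}, which strengthens $\mathsf{MIP}^*=\mathsf{RE}$ \cite{JNVWY}. The passage from that theorem to equations in permutations is due to \cite{BCLV}, with a gap that depends on the Turing machine. To make the gap constant we use linearity testing \cite{BLR,NV} and expander replacement \cite{PY}. On the coding side, the gain from pairing coordinates is reminiscent of examples of Feige \cite{Feige} and Alon \cite{Alon}. Revealing coordinates one at a time is familiar from parallel repetition \cite{Raz}, and our dictatorship test follows Kalai \cite{Kalai}. The main new ingredient is a converse that extracts permutations from an arbitrary near-optimal code.

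{\it Notation: $[n]=\{1,\dots,n\}$, and logarithms are binary. Bit strings are added over $\F_2$. For permutations of a finite set, $\dist(\sigma,\sigma')$ is the fraction of points at which they differ. The restriction of a function $F$ to a set $J$ is $F_J$. Constants in $O(\cdot)$ are absolute.}

\section{Problem Statement and Preliminaries}
\subsection{Capacity and Approximation Ratio}
All alphabets are finite. Put $x_j=(w_j,w_j')$ and $x=(x_1,x_2)$, and write $W_j,W_j',X_j,X$ for blocks of $L$ i.i.d.\ copies. A code is a random variable $S$ with $H(W_j\mid W_j',S)=0$ for $j=1,2$. The optimal cost and the capacity are
\begin{equation}
H^*=\inf_{L,S}\frac{H(S)}{L},\qquad C_\cb=\frac{H(w_1,w_2)}{H^*}.
\end{equation}
Allowing a vanishing probability of error does not change them \cite[Theorem 1]{SJ}. An algorithm has \emph{ratio} $\gamma$ on a class of sources if, given a member with rational probabilities and $H^*>0$, it outputs a rational $\hat C$ with $\hat C\le C_\cb\le\gamma\hat C$. Its running time is unrestricted.

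\subsection{Matching Problems}
In a matching problem, $(w_1',w_2',w_1)$ is uniform on $[m_1]\times[m_2]\times[m]$ and $w_2=\Pi_{w_1',w_2'}(w_1)$, where $\Pi$ is a table of permutations of $[m]$. Its capacity lies in $[1,2]$.

The table also defines a unique game. Two players receive $w_1'$ and $w_2'$, answer $w_1$ and $w_2$, and win if $w_2=\Pi_{w_1',w_2'}(w_1)$. If $p_L$ is the largest probability of winning all of $L$ parallel copies with deterministic strategies, the \emph{exponent} of the game is $\mathcal E=\inf_L(-\log p_L)/L$.

\subsection{A Single-Letter Scheme}
For a random variable $u$ jointly distributed with $x$, define
\begin{equation}
B_j(u)=I(x;u\mid w_j')+H(w_1\mid u,w_1')+H(w_2\mid u,w_2'),\qquad \Hsl=\min_u\max_{j}B_j(u).
\end{equation}
The transmitter can quantize $X$ to a $u$-codeword, bin it so that both users recover it, and then bin each message separately. Hence $H^*\le\Hsl$ \cite{HB,Kaspi}. By the support lemma, $u$ needs at most one more value than $x$, so $\Hsl$ is computable to any precision. The set of pairs $(B_1,B_2)$ is convex, by time-sharing.

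\subsection{Introductory Examples}
\subsubsection{Example 1: The Source CB$_2$}
In the source CB$_2$ of \cite{SJ}, $w_1',w_2'$ are bits and $w_2=w_1+z \bmod 4$, where $z=0,1,3,2$ on the cells $(w_1',w_2')=00,01,10,11$. On any three cells, $z=f_1(w_1')+f_2(w_2')$ for suitable $f_1,f_2$. Exclude a cell chosen uniformly among the three that did not occur, and let $u$ consist of that cell and $w_1+f_1(w_1')$. Both users can decode from $u$, and
\[
B_1(u)=B_2(u)=3-H(w_2'\mid u,w_1')=7/3<4-\log 3 .
\]
So the cost $4-\log3$ in \cite[Lemma 1]{SJ} is not optimal, and the tightness claim for minimally structured problems in \cite[Theorem 5]{SJ} fails. The converse there treats the pairs $(W_1',W_2')$ compatible with a value of $S$ as a product set, which they need not be. The improvement is the counterpart of a strategy for the repeated CHSH game \cite{BHHRRS}. The conclusion of \cite{SJ} that CB$_2$ costs more than $2$ bits remains true. It follows from Theorem \ref{thm:approx} below, because $\Hsl=2$ would require a decomposition of $z$ on all four cells.

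\subsubsection{Example 2: A Shared Test}
Suppose User $1$ knows $a$ and wants $(\bar a,s)$, while User $2$ knows $b$ and wants $(\bar b,s')$. All are independent and uniform, except that $s+s'=h(a,\bar a,b,\bar b)$. Let $h$ be a random-looking function that is unchanged when the barred and unbarred arguments are exchanged.

In a long block, almost every position has a partner at which these arguments are exchanged. Naming such a pairing from a fixed list costs as much as sending $\bar a$ and $\bar b$, and it lets each user read its barred symbols off its own side-information. Since partners have the same value of $h$, only half of these values need to be sent. Our construction couples several such pairings, so that the full saving is available only if they satisfy prescribed equations.

\section{Results}
\subsection{A Constant-Factor Approximation}
\begin{theorem}\label{thm:approx}
Every two-user source satisfies $H^*\le\Hsl\le\frac43H^*$. Every matching problem satisfies $\Hsl\le\frac12(3H^*-\log m)$ and $\Hsl\le\frac65H^*$.
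\end{theorem}
The proof is in Section \ref{sec:approx}. For comparison, serving the users separately guarantees only the factor $2$.

\subsection{There Is No Approximation Scheme}
\begin{theorem}\label{thm:main}
There is an absolute constant $\gamma_0>1$ such that no algorithm has ratio $\gamma_0$ on two-user matching problems.
\end{theorem}
We record some consequences.
\begin{enumerate}
\item The infimum of the ratios of all algorithms lies in $(1,4/3]$ for general sources, and in $(1,6/5]$ for matching problems. The $\gamma_0$ given by our proof is very close to $1$.
\item An optimization of information quantities over auxiliary variables with computable cardinality bounds is an algorithm. Every such formula therefore misses the capacity by a fixed percentage on some source. This excludes exact characterizations, and also those whose relative error tends to zero at a computable rate as the alphabets grow.
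\item The best cost at a given block length is computable, since $S$ may be taken to be the pair of decoding tables. Hence no computable function of the source bounds the block length needed to come within the factor $\sqrt{\gamma_0}$ of capacity.
\item The theorem applies to the Heegard--Berger problem, which contains computation broadcast.
\end{enumerate}

The proof passes through a problem about permutations in which only the coefficients vary.

\begin{definition}[Wiring]
A wiring $\mathcal W$ with $q$ twists consists of a finite set $P$ and triples $(i_j,\lambda_j,\mu_j)$, $j\in[q]$, where $i_j\in\{1,2,3\}$ and $\lambda_j,\mu_j$ are permutations of $P$. These act on $P\times[L]$ through the first coordinate. The defect of permutations $\pi_1,\pi_2,\pi_3$ of $P\times[L]$ is
\[
\dist(\pi_3,\pi_2\pi_1)+\sum_{j=1}^q\dist(\pi_{i_j}\lambda_j,\ \mu_j\pi_{i_j}).
\]
Its infimum over all $L,\pi_1,\pi_2,\pi_3$ is $\dft(\mathcal W)$.
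\end{definition}

\begin{lemma}\label{lem:gap}
There are absolute constants $q$ and $\eta_0>0$, and an algorithm that maps a Turing machine and a rational $\eta\in(0,1)$ to a finite list of wirings with $q$ twists, with the following properties. If the machine halts, some listed wiring has $\dft(\mathcal W)\le\eta$. Otherwise every listed wiring has $\dft(\mathcal W)\ge\eta_0$.
\end{lemma}

\begin{lemma}\label{lem:reduce}
Let $q$ be as above. There is an absolute constant $K$ such that for every sufficiently large integer $k$ there are an integer $B\ge k$ and an algorithm that maps each wiring with $q$ twists to a matching problem with $\log m\le2B|P|$, such that:
\begin{enumerate}
\item[(a)] $H^*-\log m\le(B+k\dft(\mathcal W))|P|$.
\item[(b)] If $0<\delta\le1$ and $H^*-\log m<(B+k\delta)|P|$, then $\dft(\mathcal W)\le K(\delta+1/k)$.
\end{enumerate}
Both statements also hold with $\mathcal E$ in place of $H^*-\log m$.
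\end{lemma}
The lemmas are proved in Sections \ref{sec:gap} and \ref{sec:reduce}.

{\it Proof of Theorem \ref{thm:main}:} Fix $k$ and a rational $\delta$ with $K(\delta+1/k)<\eta_0$. Given a machine, apply Lemma \ref{lem:gap} with $\eta=\delta/2$, and apply Lemma \ref{lem:reduce} to each listed wiring. If the machine halts, one of the resulting problems has $H^*\le\log m+(B+k\delta/2)|P|$. Otherwise all of them have $H^*\ge\log m+(B+k\delta)|P|$. The quotient of these thresholds exceeds $\gamma_0=1+k\delta/(8B)$, which does not depend on the machine. Since $H(w_1,w_2)$ is computable, an algorithm with ratio $\gamma_0$ would decide the halting problem.\hfill\QED

The same argument with $\mathcal E$ gives the following.
\begin{corollary}\label{cor:games}
No algorithm approximates, within the factor $\gamma_0$, the exponent of unique games with independent uniform questions.
\end{corollary}

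{\it Remark:} A two-sided single-letter bound on repeated projection games is stated in \cite[Lemma 1]{Amb}, with attribution to \cite{DS}, and is applied there to CHSH. The theorem proved in \cite{DS} concerns the one-sided collision value. The two-sided statement cannot hold for all unique games. It would bound $\mathcal E$ from below by the computable minimum of the left side of \eqref{eq:hyp} at $L=1$, and by Lemma \ref{lem:sound} that minimum would separate the two cases above. We make no claim about the exponent of CHSH itself.

\section{Proof of Theorem \ref{thm:approx}: A Single-Letter Converse}\label{sec:approx}
Write $a_j=H(w_j\mid w_j')$ and $p_j(u)=H(w_j\mid u,w_j')$. The chain rule gives
\begin{equation}\label{eq:B}
B_1(u)=a_1+I(x_2;u\mid x_1)+p_2(u),\qquad B_1(u)-B_2(u)=I(w_2';u)-I(w_1';u),
\end{equation}
and symmetrically for $B_2$. Fix a code, and let $R=H(S)/L$ and $R_j=I(X;S\mid W_j')/L$. Then $a_j\le R_j\le R$. Let $l$ be uniform on $[L]$, identify $x$ with $X(l)$, and put
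\[
u=\big(S,\ l,\ W_1'(1),\dots,W_1'(l-1),\ X_2(l+1),\dots,X_2(L)\big).
\]
Enlarging $u$ by $X_1$ at all other positions, and using that the source is i.i.d., gives
\begin{equation}\label{eq:u1}
I(x_2;u\mid x_1)\le I(X_2;S\mid X_1)/L=R_1-a_1 .
\end{equation}
The Csisz\'ar sum identity gives $L[I(x_2;u)-I(w_1';u)]=I(X_2;S)-I(W_1';S)$. Substituting $I(x_2;u)=I(w_2';u)+a_2-p_2(u)$ and $I(X_2;S)=I(W_2';S)+La_2$, we get $B_1(u)-B_2(u)=p_2(u)+R_1-R_2$. With \eqref{eq:B} and \eqref{eq:u1}, this yields
\begin{equation}\label{eq:u2}
B_1(u)\le R+p_2(u)\le R+a_2,\qquad B_2(u)\le R .
\end{equation}
Define $u'$ in the same way with the users exchanged, and couple $u,u'$ so that they are independent given $x$. The bound $B_1(u')\le R$ says that $I(x_2;u'\mid x_1)+p_2(u')\le R-a_1$. For $u''=(u,u')$, conditional independence and \eqref{eq:u1} then give $B_1(u'')\le2R-a_1$. Likewise $B_2(u'')\le2R-a_2$.

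Scale so that $R=1$, and suppose $a_1\ge a_2$. If $a_1+a_2\le4/3$, a constant $u$ shows $\Hsl\le4/3$. If $a_2\ge2/3$, use $u''$. Otherwise use $u''$ for a fraction $a_2/a_1$ of the time and $u$ for the rest. Both $B_1$ and $B_2$ are then at most
\[
1+\frac{a_2(1-a_2)}{a_1}\le1+\frac{a_2(1-a_2)}{4/3-a_2}\le\frac43 ,
\]
where the last inequality is $(3a_2-2)^2\ge0$. Letting $R\to H^*$ proves the first claim.

In a matching problem, $a_1=a_2=\log m$ and $w_1'$ is independent of $x_2$. Hence
\[
I(w_1';w_2\mid u,w_2')\le I(w_1';u,x_2)\le I(x_1;u\mid x_2).
\]
Also $H(w_2\mid u,w_1',w_2')=H(w_1\mid u,w_1',w_2')\le p_1(u)$. Adding these gives $p_2(u)\le B_2(u)-\log m\le R-\log m$. By \eqref{eq:u2}, equal time-sharing of $u$ and $u'$ gives $\Hsl\le(3R-\log m)/2$. This is at most $6R/5$ if $\log m\ge3R/5$. Otherwise $\Hsl\le2\log m\le6R/5$.\hfill\QED

\section{Proof of Lemma \ref{lem:gap}: A Constant Gap for Wirings}\label{sec:gap}
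\subsection{Results Used}
For a finite set $\Theta$, let $\Theta^\pm=\{\pm\theta:\theta\in\Theta\}$. A \emph{signed permutation} is a permutation of $\Theta^\pm$ that commutes with $\theta\mapsto-\theta$. It acts unitarily on $\mathbb C^\Theta$, with $|{-\theta}\rangle=-|\theta\rangle$. We write $\tr$ for the normalized trace and $\|R\|^2=\tr(R^*R)$. Signed permutations satisfy $\|R-R'\|^2\le4\dist(R,R')$.

A \emph{game} consists of a finite multiset of pairs of questions $e=(v_1,v_2)$, and sets $D_e\subset G=\F_2^\Lambda\times\F_2^\Lambda$ of accepted pairs of answers. A \emph{strategy} assigns to each question $v$ a projective measurement $(\mathsf P^v_a)_{a\in\F_2^\Lambda}$ on a common finite-dimensional space. Its value is $\Ex_e\sum_{z\in D_e}\tr(\mathsf P^{v_1}_{z_1}\mathsf P^{v_2}_{z_2})$, with $e$ uniform. We use three published results.

\smallskip
\noindent{\bf Fact 1} \cite[Theorem 1.1]{BCV}. An algorithm maps each Turing machine to a game with the following properties. If the machine does not halt, every strategy has value at most $1/2$. If it halts, there are homomorphisms $\alpha\mapsto\sigma_{v,\alpha}$ from $\F_2^\Lambda$ to the signed permutations of a finite set, such that $\sigma_{v_1,\alpha}$ and $\sigma_{v_2,\beta}$ commute for every pair $e$, and $\mathsf P^v_a=\Ex_\alpha(-1)^{a\cdot\alpha}\sigma_{v,\alpha}$ has value $1$. (We pad all answers to a common length $\Lambda\ge1$ with bits that are ignored.)

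\smallskip
\noindent{\bf Fact 2} \cite{Kassabov}. There is an absolute constant $q_0$ such that every finite symmetric group has a list of $q_0$ generators whose Cayley graph has expansion at least a positive absolute constant. Such a list can be found by exhaustive search.

\smallskip
\noindent{\bf Fact 3} \cite{dlS}. If positive semidefinite matrices $\mathsf M_a$ sum to the identity and $\sum_a\tr(\mathsf M_a^2)=1-\epsilon$, there is a projective measurement with $\sum_a\|\mathsf M_a-\mathsf P_a\|^2\le9\epsilon$. Expanding the square gives $1-\sum_a\tr(\mathsf M_a\mathsf P_a)\le5\epsilon$.

\smallskip
We also need the following lemma, proved in the Appendix.
\begin{lemma}\label{lem:fiber}
Let $\nu$ be a function on a finite set $T$ whose fibers have at least three elements, and let $K_\nu$ be the group of permutations of $T$ that preserve $\nu$. Suppose a permutation $\pi$ of $T\times Z$ has $\Ex_{\psi\in K_\nu}\dist(\pi\psi,\psi\pi)\le\eta$. Then $\pi$ is within $O(\eta)$ of a permutation of the form $(t,z)\mapsto(t,\sigma_{\nu(t)}z)$.
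\end{lemma}

\subsection{The Wirings}
Take the game from Fact 1. A \emph{label for $e$} is a subgroup $\mathsf H\le G$ with a linear map $\chi:\mathsf H\to\F_2$, such that every $z$ satisfying $z\cdot h=\chi(h)$ on $\mathsf H$ lies in $D_e$. Fix a linear surjection $G\to\mathsf H$ for each subgroup. Let $n_\ell$ be the number of ways to choose one label for every $e$. If $n_\ell=0$, the machine does not halt and we output the empty list. Otherwise let $\Theta_0$ have $\lceil2n_\ell/\eta\rceil$ elements. The list contains one wiring for each assignment of a label for $e$ to every $(e,\theta)$, $\theta\in\Theta_0$. The point $-\theta$ has the same labels as $\theta$.

Let $T$ be the set of tuples $t=(e,j,g,\alpha)$ with $j\in\{1,2\}$, $g\in G$ and $\alpha\in\F_2^\Lambda$. Put $\iota_1\alpha=(\alpha,0)$ and $\iota_2\alpha=(0,\alpha)$, and define
\[
\nu_1(t)=(v_j,\alpha),\qquad\nu_2(t)=(e,g),\qquad\nu_3(t)=(e,g+\iota_j\alpha).
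\]
All fibers have at least four elements. Write $t+h$ for $t$ with $g$ replaced by $g+h$. Let
\[
Y=K_{\nu_1}\times K_{\nu_2}\times K_{\nu_3}\times\{\pm1\}\times G,\qquad P=Y\times T\times\Theta_0^\pm ,
\]
and write $y=(\psi_1,\psi_2,\psi_3,\varsigma,g_0)$. The twists express the following $q=3q_0+4$ equations.
\begin{enumerate}
\item[(T1)] Each $\pi_i$ commutes with the $q_0$ generators of $\Sym(Y)$ from Fact 2, acting on $y$.
\item[(T2)] Each $\pi_i$ commutes with $(y,t,\theta)\mapsto(y,\psi_it,\varsigma\theta)$.
\item[(T3)] $\pi_3\lambda=\mu\pi_3$, where $\lambda(y,t,\theta)=(y,t+h,(-1)^{\chi(h)}\theta)$ and $\mu(y,t,\theta)=(y,t+h,\theta)$. Here $(\mathsf H,\chi)$ is the label of $(e,\theta)$, and $h$ is the image of $g_0$ in $\mathsf H$.
\end{enumerate}
The role of (T1) is to make $\pi_i$ ignore $y$. Then $y$ serves as a random seed, and one equation tests a whole family of equations. Below, $P\times[L]=Y\times T\times\Theta^\pm$ with $\Theta=\Theta_0\times[L]$.

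\subsection{The Machine Halts}
Let the $\sigma_{v,\alpha}$ of Fact 1 act on $\Theta_*^\pm$. Then $\sigma_{e,(\alpha,\beta)}=\sigma_{v_1,\alpha}\sigma_{v_2,\beta}$ is an action of $G$. Give $(e,\theta)$ the subgroup $\mathsf H=\{h:\sigma_{e,h}\theta=\pm\theta\}$, with $\chi$ defined by $\sigma_{e,h}\theta=(-1)^{\chi(h)}\theta$. If $z\cdot h=\chi(h)$ on $\mathsf H$, then
\[
\langle\theta|\mathsf P^{v_1}_{z_1}\mathsf P^{v_2}_{z_2}|\theta\rangle=|\mathsf H|/|G|>0 .
\]
The projection $\mathsf P^{v_1}_{z_1}\mathsf P^{v_2}_{z_2}$ is thus nonzero, so $z\in D_e$. Hence $(\mathsf H,\chi)$ is a label. It is constant on orbits because $G$ is abelian.

Choose the labeling of $\Theta_0$ in which each of the $n_\ell$ label vectors has frequency within $1/|\Theta_0|$ of its frequency in $\Theta_*$. With $L=|\Theta_*|$, identify $\Theta$ with $|\Theta_0|$ copies of $\Theta_*$ so that the labels agree on all but a fraction $\eta/2$ of the points. Put
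\[
\pi_i(y,t,\theta)=(y,t,\sigma_{\nu_i(t)}\theta).
\]
Then $\pi_3=\pi_2\pi_1$, (T1) and (T2) hold exactly. Equation (T3) holds wherever $\theta$ and $\sigma_{\nu_3(t)}\theta$ are both correctly labeled. The defect is at most $\eta$.

\subsection{The Machine Does Not Halt}
Suppose some listed wiring has permutations of defect $\epsilon$. We build a strategy of value $1-O(\sqrt\epsilon)$. By Fact 1, this bounds $\epsilon$ from below by an absolute constant $\eta_0$.

Consider the map $\psi\mapsto\psi^{-1}\pi_i\psi$ on $\Sym(Y)$. By (T1), it changes by $O(\epsilon)$ in $\dist$ along each edge of the Cayley graph. Since $\dist$ is a nonnegative combination of cut metrics, expansion bounds the average change over all pairs by $O(\epsilon)$. That is, $\pi_i$ commutes with a uniform element of $\Sym(Y)$ up to $O(\epsilon)$. By Lemma \ref{lem:fiber} we may assume that $\pi_i$ fixes $y$ and does not depend on it, at the cost of a constant factor in the defect.

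Now (T2) says that $\pi_i$ commutes, up to $O(\epsilon)$, with a uniform element of $K_{\nu_i}$ and with the sign flip. By Lemma \ref{lem:fiber} again, we may assume that $\pi_1,\pi_2,\pi_3$ act on $\theta$ alone, by permutations $R_{v,\alpha}$, $R'_{e,g}$, $R''_{e,g}$ indexed by $\nu_1,\nu_2,\nu_3$. Each of these can be made a signed permutation by changing it only where it fails to commute with the sign flip. The equation $\pi_3=\pi_2\pi_1$ and the last coordinate of (T3) give, for $j=1,2$,
\begin{align}
\Ex_{e,g,\alpha}\,\big\|R''_{e,g+\iota_j\alpha}-R'_{e,g}R_{v_j,\alpha}\big\|^2&=O(\epsilon),\label{eq:tri}\\
\Ex_{e,g,\theta}\,\Ex_{h\in\mathsf H}\,\big|R''_{e,g+h}|\theta\rangle-(-1)^{\chi(h)}R''_{e,g}|\theta\rangle\big|^2&=O(\epsilon).\label{eq:lab}
\end{align}
Let $\hat R_{v,a}=\Ex_\alpha(-1)^{a\cdot\alpha}R_{v,\alpha}$, and define $\hat R'_{e,z}$ and $\hat R''_{e,z}$ likewise for $z\in G$. By Parseval's identity, each of these families satisfies $\sum\hat R^*\hat R=\sum\hat R\hat R^*=I$. For fixed $(e,\theta)$, the average in \eqref{eq:lab} equals $2\sum_z|\hat R''_{e,z}|\theta\rangle|^2$, summed over the $z$ that disagree with $\chi$ on $\mathsf H$. These include all $z\notin D_e$. Applying Parseval's identity to \eqref{eq:tri} as well, we obtain
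\begin{align}
\Ex_e\sum_{z\notin D_e}\|\hat R''_{e,z}\|^2&=O(\epsilon),\label{eq:f1}\\
\Ex_e\sum_{z,a}\big\|1[a=z_j]\hat R''_{e,z}-\hat R'_{e,z}\hat R_{v_j,a}\big\|^2&=O(\epsilon).\label{eq:f2}
\end{align}
Let $\mathsf M^v_a=\hat R_{v,a}^*\hat R_{v,a}$ and $\mathsf M'_a=\sum_{z:z_j=a}\hat R'^*_{e,z}\hat R'_{e,z}$. The terms $a\ne z_j$ of \eqref{eq:f2} show that
\[
\Ex_e\sum_a\tr(\mathsf M'_a\hat R_{v_j,a}\hat R_{v_j,a}^*)\ge1-O(\epsilon).
\]
Since $\sum_a\tr(\mathsf M_a'^2)\le1$, Cauchy--Schwarz gives $\Ex_e\sum_a\tr((\mathsf M^{v_j}_a)^2)\ge1-O(\epsilon)$. Fact 3 therefore supplies projective measurements $\mathsf P^v$ with $\Ex_e\sum_a\|\hat R_{v_j,a}(I-\mathsf P^{v_j}_a)\|^2=O(\epsilon)$. Using $\mathsf M'_a\le I$ and the terms $a=z_j$ of \eqref{eq:f2}, we get $\Ex_e\sum_z\|\hat R''_{e,z}(I-\mathsf P^{v_j}_{z_j})\|^2=O(\epsilon)$ for both $j$. Hence
\[
\Ex_e\sum_z\big\|\hat R''_{e,z}-\hat R''_{e,z}\mathsf P^{v_1}_{z_1}\mathsf P^{v_2}_{z_2}\big\|^2=O(\epsilon).
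\]
Each $\hat R''_{e,z}$ is a contraction, so $\|\hat R''_{e,z}\mathsf P^{v_1}_{z_1}\mathsf P^{v_2}_{z_2}\|^2\le\tr(\mathsf P^{v_1}_{z_1}\mathsf P^{v_2}_{z_2})$. By \eqref{eq:f1} and the triangle inequality, the value of $\mathsf P$ is $1-O(\sqrt\epsilon)$.\hfill\QED

\section{Proof of Lemma \ref{lem:reduce}: From Wirings to Matching Problems}\label{sec:reduce}
We use two lemmas that are proved in the Appendix. The first is a two-source extractor in the sense of \cite{CG}. Given a threshold $\kappa$, say that a random variable $\hat y$ is \emph{predictable from} $\Gamma$ on the event $\{p(\hat y\mid\Gamma)>2^{-\kappa}\}$. On this event $\hat y$ lies in a list of fewer than $2^\kappa$ values determined by $\Gamma$. Consequently, if $D$ is a function of $\hat y$ with $\ell>\kappa$ bits, then
\begin{equation}\label{eq:count}
(\ell-\kappa)\Pr[\hat y\text{ is predictable from }\Gamma]\le\ell+1-H(D\mid\Gamma).
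\end{equation}

\begin{lemma}\label{lem:ext}
Let $\kappa\le n$ and $2^\kappa\ge5(n+t)4^t$. One can compute $h:\{0,1\}^n\times\{0,1\}^n\to\F_2^t$ such that, for all random $\hat y=(y,s)$ and $\hat z=(z,s')$ with $s+s'=h(y,z)$, and all $\Gamma$,
\[
I(\hat y;\hat z\mid\Gamma)\ge t\Pr[\text{neither $\hat y$ nor $\hat z$ is predictable from }\Gamma]-2 .
\]
\end{lemma}

Call a random subset of a finite set $\Omega$ \emph{$1/3$-random} if it contains each point independently with probability $1/3$.

\begin{lemma}\label{lem:dict}
Let $f$ be a $\{0,1\}$-valued function on the subsets of $\Omega$. Assign each point independently and uniformly to one of $J_1,J_2,J_3$, and let $p=\Pr[f(J_1)+f(J_2)+f(J_3)\ne1]$. Then some $\omega\in\Omega$ has $\Pr[f(J)\ne1[\omega\in J]]=O(p)$ for a $1/3$-random $J$.
\end{lemma}

\subsection{The Source}
Put $E=2q+6$, $d=k^3$ and $n=k^{E+3}$. A \emph{family} assigns a bit string to each point of $P$. Over a block it becomes a function on $\Omega=P\times[L]$, and we put $N=|\Omega|$. The families are as follows, with $e\in[E]$.
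\begin{center}
\begin{tabular}{c|c|c|c}
User&side-information&demanded&bits per point\\\hline
1&$A_1,A_2,A_3,\ Q_0,\dots,Q_q$&$\bar A_1,\bar A_2,\bar A_3,\ \bar Q_0,\dots,\bar Q_q,\bar Q_*$&$d$\\
1&seeds $a_e$&$\bar a_e$&$n$\\
2&seeds $b_e$&$\bar b_e$&$n$\\
2&tags $c_e$&$\bar c_e$&$k^{E+3-e}$
\end{tabular}
\end{center}
There are $E$ \emph{links}, numbered arbitrarily by $e\in[E]$. A link is a triple $(i,F,G)$, and it is meant to enforce $F=G\circ\pi_i$. They are:
\begin{itemize}
\item the \emph{anchor} links $(i,\emptyset,\emptyset)$ for $i=1,2,3$;
\item $(i_j,\bar Q_j,Q_j)$ and $(i_j,\ \bar Q_j\circ\lambda_j,\ Q_j\circ\mu_j)$ for $j\in[q]$;
\item $(2,\bar Q_0,Q_0)$, $(1,\bar Q_*,\bar Q_0)$ and $(3,\bar Q_*,Q_0)$.
\end{itemize}
Link $e=(i,F,G)$ has a left and a right \emph{port} at each point $\omega$. A port has a string $y$ belonging to User $1$ and a string $z$ belonging to User $2$, padded with zeros to $2n$ bits:
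\begin{align*}
\text{left:}&& y&=(a_e,\bar A_i,F)(\omega),& z&=(\bar b_e,c_e)(\omega),\\
\text{right:}&& y&=(\bar a_e,A_i,G)(\omega),& z&=(b_e,\bar c_e)(\omega).
\end{align*}
Each port also has $k$-bit strings $s$ and $s'$, demanded by Users $1$ and $2$. We call $(y,s)$ and $(z,s')$ the two users' \emph{values} at the port. Let $h$ be given by Lemma \ref{lem:ext} with input length $2n$, $t=k$ and $\kappa=k^2$. This is possible for large $k$.

In one source symbol, let $\alpha$ and $\beta$ list the barred families of Users $1$ and $2$, each extended by unused bits to the length $r=2En|P|$. The messages are $w_1=(\alpha,\text{all }s)$ and $w_2=(\beta,\text{all }s')$, so that $\log m=r+2Ek|P|$. Let $n_0=4r(1+3\log m)$, and let $g$ be given by Lemma \ref{lem:ext} with input length $n_0$, $t=r$ and $\kappa=n_0/2$.

The side-information $w_1'$ consists of the unbarred families of User $1$, a string $\xi\in\{0,1\}^{n_0}$ and a string $\xi_0\in\F_2^r$. The side-information $w_2'$ consists of the unbarred families of User $2$ and a string $\xi'\in\{0,1\}^{n_0}$. The variables $w_1',w_2',w_1$ are independent and uniform, and $w_2$ is defined by
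\begin{equation}\label{eq:match}
\beta=\alpha+\xi_0+g(\xi,\xi'),\qquad s'=s+h(y,z)\quad\text{at every port}.
\end{equation}
For fixed side-information, $w_1\mapsto w_2$ is a bijection. So this is a matching problem. Set $B=2En+Ek$. Then $B|P|=r+Ek|P|$ and $\log m\le2B|P|$.

\subsection{Achievability: Part (a)}
Take permutations of $P\times[L_0]$ with defect $\eta$. Replace $[L_0]$ by $[L_0]\times\mathbb Z_3$, so that $L=3L_0$. Let $\pi_1,\pi_2$ add $1$ to the new coordinate and let $\pi_3$ add $2$. The defect is unchanged. Call a block of families \emph{consistent} if
\begin{gather*}
\bar A_i=A_i\circ\pi_i,\qquad\bar Q_j=Q_j\circ\pi_{i_j}\ (j\in[q]),\qquad\bar Q_0=Q_0\circ\pi_2,\qquad\bar Q_*=\bar Q_0\circ\pi_1,\\
\bar a_e\circ\pi_i=a_e,\qquad\bar b_e=b_e\circ\pi_i,\qquad\bar c_e\circ\pi_i=c_e\qquad\text{for each link }e=(i,F,G).
\end{gather*}
A consistent block has three properties.
\begin{enumerate}
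\item Each user can compute its barred families from its own side-information.
\item The left port of a link $(i,F,G)$ at $\omega$ and its right port at $\pi_i\omega$ have the same $(y,z)$, with at most $\eta N$ exceptions in total, at known places. So $(E+\eta)kN$ bits describe all values of $h$.
\item A uniformly random consistent block is uniform at each of the $L$ positions. Indeed, because of the $\mathbb Z_3$ coordinate, the barred entries at one position copy distinct unbarred entries at other positions.
\end{enumerate}

We turn this into a code by the covering argument of \cite{Ahlswede}. Let $r'\le2r$ be the number of barred bits in one symbol. The families in a source symbol are jointly uniform, because of $\xi_0$, and consistent blocks form a fraction $2^{-Lr'}$ of all blocks of families. Concatenate many consistent blocks to a total length $M$. By the third property and the law of large numbers, some type class $\mathcal T$, whose type tends to uniform, has a fraction $2^{-Mr'-o(M)}$ of such concatenations. Random choice then gives $2^{Mr'+o(M)}$ permutations of the $M$ positions such that each member of $\mathcal T$ becomes a concatenation of consistent blocks under one of them.

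With probability tending to $1$, the source families differ from a member of $\mathcal T$ in $o(M)$ positions. The transmitter sends these positions with both versions of their contents, and the index of a suitable permutation. It also sends the unused bits of $\alpha$ and $\beta$, every $s$, and the values of $h$. Both users can now decode. The cost per symbol tends to at most
\[
2r+2Ek|P|+(E+\eta)k|P|=\log m+(B+k\eta)|P|.
\]

In the game, the players answer with the consistent families, zero unused bits and $s=0$. For $s'$ they use the most likely vector of values of $h$, which has probability at least $2^{-(E+\eta)kN}$. The first equation of \eqref{eq:match} holds independently with probability $2^{-Lr}$. Hence $\mathcal E\le(B+k\eta)|P|$.

\subsection{Converse: Part (b)}
\begin{lemma}\label{lem:sound}
Let $(X_1,X_2,S)$ have any joint distribution under which each of the $L$ symbols satisfies \eqref{eq:match}. Let $\Delta_j=L\log m_j-H(W_j'\mid S)$ and $0<\delta\le1$. If
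\begin{equation}\label{eq:hyp}
I(X_1;X_2\mid S)+\tfrac12(\Delta_1+\Delta_2)\le(B+k\delta)N,
\end{equation}
then $\dft(\mathcal W)=O(\delta+1/k)$.
\end{lemma}

Part (b) follows from this lemma. For a code, $\Delta_j=I(W_j';S)$ and
\begin{align*}
H(S)\ge I(X;S\mid W_1')&=L\log m+I(X_2;S)+I(X_1;X_2\mid S)-I(X_1;X_2)\\
&=L\log m+I(X_1;X_2\mid S)+\Delta_2,
\end{align*}
because $I(X_2;S)=\Delta_2+L\log m$ and $I(X_1;X_2)=L\log m$. Averaging with the symmetric bound gives \eqref{eq:hyp}. For a strategy in the game, condition on winning and let $S$ be constant. Then $-\log p_L=I(X_1;X_2)+\Delta_1+\Delta_2$ for an optimal strategy, which again gives \eqref{eq:hyp}.

It remains to prove Lemma \ref{lem:sound}. Put $\epsilon=\delta+1/k$. An \emph{outcome} is a realization of $(X,S)$.

\subsubsection*{Step 1: Removing the long strings}
Let $U$ be $X_1$ without $\xi,\xi_0$, and let $V$ be $X_2$ without $\xi'$. At position $l$, put $\hat y_l=(\xi,\alpha+\xi_0)$ and $\hat z_l=(\xi',\beta)$. Let $\Gamma_l$ consist of $S,U,V$ and the earlier $\hat y,\hat z$. By the chain rule,
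\[
I(X_1;X_2\mid S)\ge I(U;V\mid S)+\sum_lI(\hat y_l;\hat z_l\mid\Gamma_l).
\]
The right side of \eqref{eq:hyp} is at most $L\log m$. So, given $S$, $X_2$ and the rest of $X_1$, the entropy of the $L$ strings $\xi$ falls short of $Ln_0$ by at most $\Delta_1+I(X_1;X_2\mid S)+L\log m\le3L\log m$. The same holds for $\xi'$. By \eqref{eq:count}, the expected number of positions at which $\hat y_l$ or $\hat z_l$ is predictable from $\Gamma_l$ is at most $4L(1+3\log m)/n_0=L/r$. Lemma \ref{lem:ext} bounds the sum from below by $L(r-3)$. Therefore
\begin{equation}\label{eq:budget}
I(U;V\mid S)+\tfrac12(\Delta_1+\Delta_2)\le(E+\delta)kN+3N .
\end{equation}
All the strings $s,s'$ together have $O(kN)$ bits. So \eqref{eq:budget} implies:
\begin{quote}
$(*)$ The unbarred families of User $1$ have joint entropy within $O(kN)$ of the maximum, given $(S,V,\text{all }s)$. The same holds for User $2$, given $(S,U,\text{all }s')$.
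\end{quote}

\subsubsection*{Step 2: Left ports predict right ports}
Fix a link $e=(i,F,G)$ and a set $J\subset\Omega$. Visit $EN+|J|$ ports, revealing one value at each, in four stages.
\begin{enumerate}
\item At all right ports of the links $e'>e$, reveal the value of User $2$.
\item At the left ports of $e$ at the points of $J$, reveal the value of User $1$.
\item At all right ports of $e$, reveal the value of User $2$.
\item At all left ports of the links $e'<e$, reveal the value of User $1$.
\end{enumerate}
Let $\hat y_\tau,\hat z_\tau$ be the two values at the $\tau$th port, and let $\Gamma_\tau$ consist of $S$ and the values revealed earlier. For any $\Gamma$ and any function $\hat y$ of $U$, we have $I(U;V\mid\Gamma)=I(\hat y;V\mid\Gamma)+I(U;V\mid\Gamma,\hat y)$, and symmetrically for functions of $V$. Hence
\begin{equation}\label{eq:reveal}
I(U;V\mid S)\ge\sum_\tau I(\hat y_\tau;\hat z_\tau\mid\Gamma_\tau).
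\end{equation}
Let $C_e(J)$ be the set of points at which, in stage 3, the value of User $1$ is predictable from $\Gamma_\tau$. It is a function of $J$ and the outcome. We claim that the expected number of all other predictable values is $O(N/k)$. There are three kinds, and for each we apply $(*)$, the chain rule and \eqref{eq:count}.
\begin{itemize}
\item \emph{Revealed values.} Each contains a new $n$-bit seed. The history is determined by the earlier seeds of that user, the variables conditioned on in $(*)$, and the families $\bar A,\bar Q$ or $\bar c$, which have $O(nN/k)$ bits. So the seeds lose $O(nN/k)$ bits of entropy in total.
\item \emph{Values of User $1$ in stage 1.} Each contains an entry of one of $A_1,A_2,A_3$, and the history is a function of $(S,V)$. The total loss is $O(kN)$ bits, against $d=k^3$ bits per entry.
\item \emph{Values of User $2$ in stages 2 and 4.} For a link $e'\le e$, each contains an entry of $c_{e'}$. The history is determined by $S$, $U$, all $s'$, the seeds $b$, and the families $\bar c_{e''}$ with $e''>e'$. The latter are shorter than $c_{e'}$ by a factor of at least $k$. So $c_{e'}$ loses a fraction $O(1/k)$ of its entropy.
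\end{itemize}
By Lemma \ref{lem:ext}, the right side of \eqref{eq:reveal} is at least $k\big(EN+|J|-\Ex|C_e(J)|\big)-O(N)$. Comparing with \eqref{eq:budget} gives
\begin{equation}\label{eq:large}
\Ex|C_e(J)|\ge|J|-O(\epsilon N).
\end{equation}

Let $\Sigma$ consist of $S$, $V$, all $s$ and all seeds $a$. The history in stage 3 is determined by $J$, $\Sigma$ and $(\bar A_i,F)_J$. So for every $J$ and every outcome, each entry of $(A_i,G)$ on $C_e(J)$ lies in a list of fewer than $2^{k^2}$ values determined by these data. Thus, for any random $J$, even one that depends on the outcome,
\begin{equation}\label{eq:list}
H\big((A_i,G)_{C_e(J)}\ \big|\ \Sigma,\ J,\ C_e(J),\ (\bar A_i,F)_J\big)\le k^2N=dN/k .
\end{equation}

\subsubsection*{Step 3: Counting rules}
From now on, entropies are conditioned on $\Sigma$ and on the boundedly many random subsets of $\Omega$ under discussion. Each such subset has at most $N$ bits of entropy, which is $O(\epsilon dN)$. We use the following conventions.
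\begin{itemize}
\item $|J|$ is the expected size of a random set, and $a\lesssim b$ means $a\le b+O(\epsilon N)$.
\item $\mathcal P\to\mathcal Q$ means $H(\mathcal Q\mid\mathcal P)=O(\epsilon dN)$. Boundedly many arrows may be composed or combined.
\item A tuple of $d$-bit families is \emph{fresh} if its entropy is within $O(\epsilon dN)$ of its length. By $(*)$, the tuple $(A_1,A_2,A_3,Q_0,\dots,Q_q)$ is fresh.
\item A random set is \emph{typical} if it is $1/3$-random given every outcome. The image of a typical set under a permutation that depends on the outcome is typical.
\end{itemize}
A restriction of a fresh tuple to random sets has entropy $d$ times its expected number of entries, up to $O(\epsilon dN)$, since the other entries cannot make up a larger shortfall. This gives two rules.
\begin{enumerate}
\item[(R1)] Suppose $\mathcal P\to\mathcal Q$, where $\mathcal P$ consists of $d$-bit entries and $\mathcal Q$ is a restriction of a fresh tuple. Then the expected numbers of entries satisfy $\#\mathcal Q\lesssim\#\mathcal P$.
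\item[(R2)] Suppose $F$ and $G$ are each fresh, $F_J\to G_C$ and $F_{J'}\to G_C$. Then $|C|\lesssim|J\cap J'|$.
\end{enumerate}
For (R2), note that $H(G_C)\le I(F_J;F_{J'})+H(G_C\mid F_J)+H(G_C\mid F_{J'})$, and that $I(F_J;F_{J'})$ is $d|J\cap J'|$ up to $O(\epsilon dN)$.

\subsubsection*{Step 4: The anchor links yield permutations}
Fix $i$. Write $A=A_i$ and $\bar A=\bar A_i$, and write $C(J)$ for the set of the $i$th anchor link. By \eqref{eq:list}, $\bar A_J\to A_{C(J)}$. Taking $J=\Omega$ and using \eqref{eq:large} gives $\bar A\to A$. So $\bar A$ is fresh.

Let $J_1,J_2,J_3$ be a uniformly random partition of $\Omega$, independent of the outcome. By (R2), the sets $C(J_1),C(J_2),C(J_3)$ have pairwise intersections of expected size $O(\epsilon N)$. By \eqref{eq:large}, their expected sizes add up to at least $N-O(\epsilon N)$. So a uniformly random point lies in exactly one of them with probability $1-O(\epsilon)$.

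For each outcome and each point $\omega$, apply Lemma \ref{lem:dict} to $f(J)=1[\omega\in C(J)]$, and call the resulting point $\phi(\omega)$. This defines a map $\phi:\Omega\to\Omega$ that depends on the outcome. For every typical $J$ we have $|C(J)\,\triangle\,\phi^{-1}(J)|\lesssim0$, and therefore $\bar A_J\to A_{\phi^{-1}(J)}$.

Next we show that $\phi$ is nearly a bijection. Let $J'$ agree with $J$ on $\phi(\Omega)$ and be resampled elsewhere. Then $J'$ is typical and $\phi^{-1}(J')=\phi^{-1}(J)$. By (R2),
\[
N/3=|\phi^{-1}(J)|\lesssim|J\cap J'|=\tfrac13|\phi(\Omega)|+\tfrac19\big(N-|\phi(\Omega)|\big),
\]
so $N-|\phi(\Omega)|\lesssim0$. For each outcome, choose a permutation $\pi_i$ that sends every point of $\phi(\Omega)$ to one of its preimages. Then $|\phi^{-1}(J)\,\triangle\,\pi_iJ|\lesssim0$, and
\begin{equation}\label{eq:anchor}
(\bar A_i)_J\to(A_i)_{\pi_iJ}\qquad\text{for every typical }J .
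\end{equation}

\subsubsection*{Step 5: The other links yield the equations}
Let $e=(i,F,G)$ be a link that is not an anchor link. We check first that $(A_i,G)$ is fresh. This is immediate unless $e=(1,\bar Q_*,\bar Q_0)$. In that case, \eqref{eq:large} and \eqref{eq:list} for the link $(2,\bar Q_0,Q_0)$ and $J=\Omega$ give $(A_1,\bar A_2,\bar Q_0)\to(A_1,A_2,Q_0)$. The right side is fresh and both sides have the same length, so the left side is fresh too.

Let $J$ be typical and $C=C_e(J)$. By \eqref{eq:list} and \eqref{eq:anchor},
\[
(\bar A_i,F)_J\to\big((A_i)_{\pi_iJ\cup C},\ G_C\big).
\]
Rule (R1) gives $|\pi_iJ\cup C|+|C|\lesssim2|J|$, while $|J|\lesssim|C|$ by \eqref{eq:large}. Hence $|\pi_iJ\setminus C|\lesssim0$, and $(\bar A_i,F)_J\to G_{\pi_iJ}$.

Now add $\bar A_1,\bar A_2,\bar A_3$ to $\Sigma$. Each $Q_j$ remains fresh, because $(\bar A_1,\bar A_2,\bar A_3,Q_j)\to(A_1,A_2,A_3,Q_j)$ shows that the tuple on the left was fresh. With the new conditioning,
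\begin{equation}\label{eq:transport}
F_J\to G_{\pi_iJ}\qquad\text{for every non-anchor link }(i,F,G)\text{ and every typical }J.
\end{equation}
Apply \eqref{eq:transport} to the two links of the $j$th twist, with the sets $\lambda_jJ$ and $J$ respectively. Apply it also to the last three links, with the sets $\pi_1J$, $J$ and $J$. This gives
\[
(\bar Q_j)_{\lambda_jJ}\to(Q_j)_{\pi_{i_j}\lambda_jJ\,\cup\,\mu_j\pi_{i_j}J},\qquad(\bar Q_*)_J\to(Q_0)_{\pi_2\pi_1J\,\cup\,\pi_3J}.
\]
By (R1), each union has expected size $\lesssim N/3$. On the other hand, if $J$ is typical and $\sigma,\sigma'$ are permutations that depend on the outcome, then
\[
|\sigma J\cup\sigma'J|=N/3+\tfrac29N\,\Ex\dist(\sigma,\sigma').
\]
So each of the $q+1$ terms in the defect of $(\pi_1,\pi_2,\pi_3)$ has expectation $O(\epsilon)$. Some outcome has defect $O(\epsilon)$. This proves Lemma \ref{lem:sound}, and with it Lemma \ref{lem:reduce}.\hfill\QED

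\section{Conclusion}
The capacity of two-user computation broadcast can be computed to within a constant factor, but not to within every constant factor. This holds already for matching problems, so a complete solution of that class is impossible, even an approximate one. What remains is to find the best ratio. Our bounds leave a wide interval, and we do not know whether any algorithm has a better worst-case ratio than the single-letter scheme. The construction also uses large message alphabets, so exact formulas may still exist for restricted classes such as matching problems with binary messages. Finally, the growth of the best ratio with the number of users is open.

\section*{Appendix: Proofs of Lemmas \ref{lem:fiber}, \ref{lem:ext} and \ref{lem:dict}}
{\it Proof of Lemma \ref{lem:fiber}:} Choose $(t,z)$ uniformly and write $\pi(t,z)=(t',z')$. Let $\psi$ be uniform in $K_\nu$, and let $\psi_0$ be uniform in the stabilizer of $t$. Each of $\psi$ and $\psi\psi_0$ is uniform and independent of $(t,z)$. So, except with probability $2\eta$,
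\[
(\psi t',z')=\pi(\psi t,z)=\pi(\psi\psi_0t,z)=(\psi\psi_0t',z'),
\]
which forces $\psi_0t'=t'$. If $t'\ne t$, the latter has probability at most $1/2$. Hence $\Pr[t'\ne t]\le4\eta$.

For each $t$, the map $z\mapsto z'$ is injective where $t'=t$. Extend it to a permutation $\sigma_t$. Then $\pi$ is within $4\eta$ of $(t,z)\mapsto(t,\sigma_tz)$, so $\Ex_{t,\psi}\dist(\sigma_t,\sigma_{\psi t})\le9\eta$. Since $\psi t$ is uniform in the fiber of $t$, it suffices to take in each fiber the $\sigma_t$ with the least average distance to the others.\hfill\QED

\medskip
\noindent{\it Proof of Lemma \ref{lem:ext}:} Call $((y,s),(z,s'))$ an edge if $s+s'=h(y,z)$, and choose $h$ uniformly at random. Between two given sets of $2^\kappa$ vertices, the number of edges is a sum over $(y,z)$ of independent terms in $[0,2^t]$, with total mean $2^{2\kappa-t}$. By the Chernoff bound, it exceeds twice its mean with probability at most $\exp(-4^{\kappa-t}/3)$. There are at most $2^{2(n+t)2^\kappa}$ pairs of such sets. By the assumption on $\kappa$, some $h$ has edge density at most $2^{1-t}$ on all of them, and it can be found by exhaustive search.

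A distribution with all masses at most $2^{-\kappa}$ is a mixture of uniform distributions on such sets. So the bound $2^{1-t}$ holds for the mass of the edges under any product of two sub-probability vectors with entries at most $2^{-\kappa}$.

Fix a value of $\Gamma$, and consider the set of edges with both ends unpredictable. It has mass at most $2^{1-t}$ under the product of the conditional marginals. Under the joint law, its mass $p$ is the probability that neither value is predictable. Data processing for divergence gives $I(\hat y;\hat z)\ge p(t-1)-1\ge pt-2$. Now average over $\Gamma$.\hfill\QED

\medskip
\noindent{\it Proof of Lemma \ref{lem:dict}:} Expand $f$ in the Fourier basis of the $1/3$-biased cube. The indicators of $\omega\in J_1$ and $\omega\in J_2$ have correlation $-1/2$. Therefore
\[
4p\ge\Ex\big(f(J_1)+f(J_2)+f(J_3)-1\big)^2=(3\Ex f-1)^2+3\sum_{T\ne\emptyset}\big(1+2(-\tfrac12)^{|T|}\big)\hat f(T)^2 .
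\]
It follows that $|\Ex f-1/3|\le\sqrt p$ and $\sum_{|T|\ge2}\hat f(T)^2\le2p$. The Friedgut--Kalai--Naor theorem \cite{FKN}, in its biased form \cite{Nayar}, states that a Boolean function on this cube with Fourier weight $\zeta$ above level one differs with probability $O(\zeta)$ from a Boolean function of at most one coordinate. Such a function has mean $0$, $1/3$, $2/3$ or $1$, and the mean is $1/3$ only for $1[\omega\in J]$. This proves the lemma when $p$ is below an absolute constant. For larger $p$ it is trivial.\hfill\QED

\end{document}
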